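\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1}}
\numberwithin{equation}{section}

\begin{document}

\title[Limits of Calabi--Yau hypersurfaces]{Limits of Calabi--Yau hypersurfaces and boundary regularity in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the collapsing conjecture of Gross--Wilson and Kontsevich--Soibelman for the standard degenerations of Calabi--Yau hypersurfaces of $\mathbb P^{n+1}$, in every dimension. The rescaled Ricci-flat metrics converge to a topological $n$-sphere, which carries a smooth Monge--Amp\`ere metric outside a set of Hausdorff dimension $n-2$. We also show that all tangent cones of the limit are Euclidean, and we find the logarithmic behaviour of the limit at every singular point. The proofs rest on a reflection argument for an optimal transport problem between two simplices.
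\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $f$ be a homogeneous polynomial of degree $n+2$ whose restriction to each coordinate subspace of $\mathbb P^{n+1}$ is nonzero and has smooth zero set. A generic polynomial and the Fermat polynomial $\sum z_i^{n+2}$ are examples. For small $t\neq0$ we consider the Calabi--Yau manifolds
$$X_t:=\{z_0z_1\cdots z_{n+1}+tf(z)=0\}\subset\mathbb P^{n+1},\qquad s:=-\log|t|.$$
When $n=3$ these are quintic threefolds. By Yau's theorem there is a function $\Phi_t$ on the cone over $X_t$, with $\Phi_t(\lambda z)=\Phi_t(z)+\log|\lambda|$, such that $\omega_t:=\frac2s\ii\,\partial\bar\partial\Phi_t$ is a Ricci-flat K\"ahler form. We write $g_t$, $d_t$, $\vol_t$ for its metric, its distance, and its volume measure normalized to have mass one.

Motivated by mirror symmetry, Gross and Wilson \cite{GW} and Kontsevich and Soibelman \cite{KS} conjectured that maximal degenerations such as this one have a Gromov--Hausdorff limit with two properties. It should be homeomorphic to $\mathbb S^n$. Outside a closed set of Hausdorff codimension at least two, it should be an integral affine manifold whose metric is locally the Hessian of a solution of $\det D^2u=1$. Most of the early progress concerns K3 surfaces \cite{GW,OO} and hyperk\"ahler manifolds \cite{GTZ}.

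For the family above there is a natural candidate for the limit. Let
$$B:=\Bigl\{\beta\in\R^{n+2}:\ \sum_i\beta_i=1,\ \min_i\beta_i=0\Bigr\}$$
be the boundary of the standard simplex, with open faces $F_j:=\{\beta\in B:\beta_l>0\ \ \forall\, l\ne j\}$. Let
\begin{equation}\label{psi}
\psi(\beta)=\max_{\alpha\in B}\{-\alpha\cdot\beta-\varphi(\alpha)\}
\end{equation}
be the Kantorovich potential for the transport of the uniform measure of $B$ onto itself with cost $\alpha\cdot\beta$. Both $\psi$ and $\varphi$ are invariant under permutations of the coordinates. The following result was proved by Li \cite{Li1} for the Fermat family, along subsequences. In general it follows from Li's convergence theorem \cite{Li2}, whose hypothesis was verified by Hultgren, Jonsson, Mazzon, and McCleerey \cite{HJMM}.

\begin{theorem}\cite{Li1,Li2,HJMM}\label{t0}
Fix $i\ne j$ and a compact set $Z\subset F_j$ near which $\psi$ is smooth and strictly convex. Use $x_l=\beta_l$, $l\ne i,j$, as coordinates on $F_j$, and parametrize the part of $X_t$ over $Z$ by
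\begin{equation}\label{param}
z_j=1,\qquad z_l=\exp(-sx_l+\ii\,\vartheta_l)\quad(l\neq i,j),\qquad |z_i|<1.
\end{equation}
Then, as $t\to0$ and up to additive constants, $s^{-1}\Phi_t\to\psi$ in $C^2$ with respect to the variables $(x,\vartheta/s)$. Moreover, the density of $\vol_t$ with respect to the product of the uniform probability measures of $B$ and of the torus tends uniformly to $1$.
\end{theorem}

This theorem describes $X_t$ up to a set of small volume, and it does not determine the topology of the limit. For the Fermat family Li \cite{Li1} studied the subsequential limits through the metric completion of the regular set, and left open whether this completion is a sphere. Andreasson, Hultgren, Jonsson, Mazzon, and McCleerey \cite{AHJMM} then used the symmetries of $B$ and Caffarelli's boundary theory \cite{C92} to prove that $\psi$ defines a smooth metric outside a polyhedron $\Sigma$ of dimension $n-2$. For $n=2$ the behaviour of this metric at the six points of $\Sigma$ was found in \cite{JMPS}. To our knowledge, for $n\ge3$ both the topology of the limit and its behaviour at $\Sigma$ have remained open.

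In this paper we prove the conjecture for the families $X_t$ in all dimensions. In addition we show that all tangent cones of the limit are $\R^n$, and we compute the leading term of $\psi$ at every point of $\Sigma$. For the quintic this includes the two types of trivalent vertices, near which Li \cite{Li3} had constructed model metrics and proposed a renormalization flow. We use the symmetry of $B$, but no symmetry of $f$. We do not treat other degenerations, nor the existence of special Lagrangian fibrations over $\Sigma$.

\medskip
Our starting point is the boundary $\e$-regularity theory of Chen and Figalli \cite{CF}. There an almost flat boundary is removed by a reflection, so that the potential can be compared with a smooth solution of an interior problem. A comparison principle with mixed boundary data then controls the error. As in \cite{AHJMM}, the symmetries reduce \eqref{psi} to a transport problem between convex polytopes, and we wish to reflect across all the faces through a given point. Two difficulties arise.

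First, at a point of $\Sigma$ these reflections generate an infinite group, so there is no reflected solution and no small parameter to start from. The obstruction is a single number $\e$, which changes under affine rescalings. We prove that it vanishes in every blow-up limit. For this we combine the monotonicity formula of Collins and Tong \cite{CT} with a flux identity. Related results on transport maps between cones can be found in \cite{CT,CFT}.

Second, at scale $r$ the number $\e$ is of order $1/|\log r|$. Hence the errors in the iteration of \cite{CF} are not summable, and indeed $\psi$ is not $C^{1,1}$. The same flux identity allows us to compute these errors to first order, and their accumulation produces the logarithmic factors.

\medskip
The paper is organized as follows. Section 2 contains the notation and the statements. The corollaries are proved in Section 3. Sections 4 and 5 deal with blow-ups and with the expansion at $\Sigma$, and in Section 6 we return to the manifolds $X_t$.

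\section{Preliminaries and main results}

The sets
$$P:=\{\beta\in B:\beta_0\ge\dots\ge\beta_{n+1}\},\qquad Q:=\{\alpha\in B:\alpha_0\le\dots\le\alpha_{n+1}\}$$
are fundamental domains for the permutations. We call the images of $P$ the \emph{chambers} of $B$. In the coordinates $x=(\beta_1,\dots,\beta_n)$ and $y=-(\alpha_1,\dots,\alpha_n)$, the sets $P$ and $Q$ are simplices of $\R^n$ with the same volume, and $-\alpha\cdot\beta=x\cdot y$. By the rearrangement inequality, for $\beta$ in the interior of $P$ the maximum in \eqref{psi} is attained only in $Q$. Thus $u:=\psi|_P$ is the Brenier potential transporting Lebesgue measure on $P$ to Lebesgue measure on $Q$.

The two simplices are cut out by the affine functions
$$\lambda_m(x):=\beta_m-\beta_{m+1}\ge0,\qquad \mu_m(y):=\alpha_{m+1}-\alpha_m\ge0,\qquad m=0,\dots,n,$$
whose zero sets we call \emph{walls}. Set $a_m:=\nabla\lambda_m$ and $e_m:=\nabla\mu_m$. For $0<m<n$, $a_m=e_m$ is the difference of two consecutive coordinate vectors, while
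$$a_0=-(2,1,\dots,1),\quad e_0=-(1,0,\dots,0),\quad a_n=(0,\dots,0,1),\quad e_n=(1,\dots,1,2).$$
Therefore, with $\e=n+2$,
\begin{equation}\label{cartan}
a_m\cdot e_l=A_{ml}-\e\,\delta_{m0}\delta_{ln}.
\end{equation}
Here $A$ is the Cartan matrix: $A_{mm}=2$, $A_{ml}=-1$ if $|m-l|=1$, and $A_{ml}=0$ otherwise. To the wall $m$ we associate the affine reflection $R_mx:=x-\lambda_m(x)e_m$.

Let $\Sigma\subset B$ be the set of points where both the maximum and the minimum of the coordinates are attained at least twice. It is a polyhedron of dimension $n-2$, and $\Sigma\cap P=P\cap\{\lambda_0=\lambda_n=0\}$. Its complement is covered by the faces $F_j$ and by the stars $U_i:=\{\beta\in B:\beta_i>\beta_l\ \ \forall\,l\ne i\}$. On $F_j$ we use the coordinates $\beta_l$ ($l\neq i,j$) and the potential $\psi$. On $U_i$ we use the coordinates $\beta_l-\beta_j$ ($l\ne i,j$) and the potential $\psi+\beta_j$. These charts define an integral affine structure on $B\setminus\Sigma$. By \cite{AHJMM} (see also Remark \ref{rmk}) the potentials are smooth convex solutions of $\det D^2=1$. Their Hessians define a permutation-invariant metric $g$ on $B\setminus\Sigma$, equal to $D^2u$ in $P$.

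Let $d$ be the Riemannian distance of $g$, and set
\begin{equation}\label{rho}
\rho(x,x')^2:=(x-x')\cdot(\nabla u(x)-\nabla u(x')),\qquad x,x'\in P.
\end{equation}
By the Cauchy--Schwarz inequality, a segment $[x,x']\subset P\setminus\Sigma$ has length at most $\rho(x,x')$. Two points $b,b'\in B\setminus\Sigma$ can be joined outside $\Sigma$ by a bounded number of segments, each lying in a chamber and of Euclidean length at most $C|b-b'|$. Hence $d(b,b')\le C|b-b'|^{1/2}$. So $d$ extends to a continuous pseudo-distance on $B$, and $d\le\rho$ on $P$.

\medskip
We also need transport maps between unbounded sets. A \emph{transport pair} consists of closed convex sets $\Omega,\Omega'\subset\R^n$ with nonempty interior and convex functions $u,v\in C^{1,\delta}_{\rm loc}(\R^n)$, for some $\delta>0$, such that
$$u(x)=\sup_{y\in\Omega'}\{x\cdot y-v(y)\},\qquad v(y)=\sup_{x\in\Omega}\{x\cdot y-u(x)\},$$
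and $\nabla u:\Omega\to\Omega'$ is a volume-preserving homeomorphism with inverse $\nabla v$. With $\rho$ as in \eqref{rho} we define
$$\Theta(x,r):=r^{-n}\,\bigl|\{x'\in\Omega:\rho(x,x')\le r\}\bigr|.$$

\begin{proposition}\cite{C92,JS,CT}\label{known}
\begin{enumerate}
\item[(i)] The Brenier potential between two convex bodies of equal volume defines a transport pair.
\item[(ii)] Let $0\in\Omega$, $u(0)=0$, and $\nabla u(0)=0$. Then $\Theta(0,\cdot)$ is non-increasing. It is constant if and only if $\Omega,\Omega'$ are cones and $u$ is $2$-homogeneous on $\Omega$.
\item[(iii)] Consider a sequence of pairs normalized as in {\rm(ii)}, with $\inf_k\Theta_k(0,1)>0$. After volume-preserving linear changes of variables $x=L_k\xi$, a subsequence converges to a transport pair. The sets converge locally in the Hausdorff sense, the potentials converge in $C^1_{\rm loc}$, and $\Theta_k(\xi_k,r)\to\Theta(\xi,r)$ whenever $\xi_k\to\xi$.
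\end{enumerate}
\end{proposition}

Part (ii) is \cite[Theorem 3.1]{CT}. Part (iii) is the compactness behind the blow-up procedure of \cite{CT}, and we recall how it follows from the properties of sections collected in \cite[Section 2]{CT}. Let $\mathcal S,\mathcal S'$ be the centered sections of $u_k,v_k$ of height $1$ at the origin. One has $|\mathcal S|\,|\mathcal S\cap\Omega_k|\le C$, while $|\mathcal S\cap\Omega_k|\ge c$ by (ii). So $\mathcal S$ can be made comparable to the unit ball, and in the same way $|\mathcal S'|\le C$. Then $\nabla u_k(\mathcal S)$ is bounded. It contains a section of $v_k$ which lies in $\mathcal S'$ and has volume at least $c$, so $\mathcal S'$ is bounded too. The uniform local $C^{1,\delta}$ estimates for pairs normalized in this way give the convergence. Finally $\Theta_k\to\Theta$, because the sections of the limit are bounded and $\rho(\xi,\cdot)$ is strictly increasing along rays.

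\medskip
We can now state our results. The first two concern the potential $u$ on $P$.

\begin{theorem}\label{t1}
Let $x_k\in P$ and $r_k\to0$. Up to a subsequence, there are volume-preserving linear maps $L_k$ with $r_kL_k\to0$, and a proper subset $S\subset\{0,\dots,n\}$, such that the following hold in the variable $\xi$ defined by $x=x_k+r_kL_k\xi$.
\begin{enumerate}
\item[(i)] For $m\in S$, positive multiples of $\lambda_m$ converge to affine functions $\lambda_m^\infty$ with $\nabla\lambda_m^\infty\cdot\nabla\lambda_l^\infty=A_{ml}$, and $R_m$ converges to the orthogonal reflection in $\{\lambda_m^\infty=0\}$. The simplex $P$ converges to $P_\infty:=\{\lambda^\infty_m\ge0,\ m\in S\}$, and every bounded set is eventually disjoint from the other walls of $P$.
\item[(ii)] The functions
$$u_k(\xi):=r_k^{-2}\bigl[u(x)-u(x_k)-\nabla u(x_k)\cdot(x-x_k)\bigr]$$
converge in $C^1_{\rm loc}$ to a function equal to $|\xi|^2/2$ on $P_\infty$.
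\end{enumerate}
\end{theorem}

\begin{theorem}\label{t2}
Let $b\in\Sigma\cap P$ have exactly $p+1$ maximal coordinates and $q+1$ vanishing coordinates. There are a splitting $\R^n=V_I\oplus V_J\oplus V_K$, with $\dim V_I=p$ and $\dim V_J=q$, and positive definite quadratic forms $\mathfrak q_I,\mathfrak q_J,\mathfrak q_K$ on the three factors, with the following property. Write $x-b=x_I+x_J+x_K$ and $L:=\bigl|\log|x-b|\bigr|$. Then, as $x\to b$ in $P$,
\begin{multline}\label{expansion}
u(x)-u(b)-\nabla u(b)\cdot(x-b)\\
=(1+o(1))\Bigl[L^{-\frac{2q}{p+q}}\mathfrak q_I(x_I)+L^{\frac{2p}{p+q}}\mathfrak q_J(x_J)+\mathfrak q_K(x_K)\Bigr].
\end{multline}
\end{theorem}

\begin{theorem}\label{t3}
The function $d$ is a distance inducing the usual topology of $B$, and $(X_t,d_t)\to(B,d)$ in the Gromov--Hausdorff sense as $t\to0$. For any $b_k\in B$ and $r_k\to0$, the pointed spaces $(B,d/r_k,b_k)$ converge to the Euclidean space $\R^n$. Moreover, $d(x,x')/\rho(x,x')\to1$ uniformly as $|x-x'|\to0$ in $P$.
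\end{theorem}

The conjecture follows from these theorems.

\begin{corollary}\label{c1}
The Gromov--Hausdorff limit $(B,d)$ of $(X_t,d_t)$ is homeomorphic to $\mathbb S^n$. More precisely, for every $\gamma\in(0,1)$ there is $C>0$ such that
\begin{equation}\label{holder}
C^{-1}|b-b'|^{1/\gamma}\le d(b,b')\le C|b-b'|^\gamma\qquad\forall\,b,b'\in B.
\end{equation}
The set $\Sigma$ has Hausdorff dimension $n-2$ in $(B,d)$, and its complement is an integral affine manifold with a smooth Monge--Amp\`ere metric.
\end{corollary}

\begin{corollary}\label{c2}
For $b\in\Sigma\cap P$, the function $d(b,x)^2/2$ also has the expansion \eqref{expansion}. In particular, both inequalities in \eqref{holder} fail for $\gamma=1$ near every point of $\Sigma$.
\end{corollary}

\begin{remark}
For $n=2$ the factors in \eqref{expansion} are $L^{-1}$ and $L$, in agreement with \cite{JMPS}. For the quintic, $\Sigma$ is a trivalent graph. The factors are $(L^{-1},L,1)$ along its edges, and $(L^{-2/3},L^{-2/3},L^{4/3})$ or $(L^{-4/3},L^{2/3},L^{2/3})$ at its vertices.
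\end{remark}

\section{Proof of the corollaries}

\noindent\emph{Proof of Corollary \ref{c1}.}
By Theorem \ref{t3} we only need to prove \eqref{holder}, which also gives the dimension of $\Sigma$. For $x\in P$, let $H(x,r)$ be the mean value of $D^2u$ over the convex set
$$\{x'\in P:u(x')-u(x)-\nabla u(x)\cdot(x'-x)\le r^2\}.$$
By the divergence theorem, such mean values pass to the limit under $C^1$ convergence of the functions and Hausdorff convergence of the sets. So in Theorem \ref{t1} we have $L_k^TH(x_k,\tau r_k)L_k\to\Id$, uniformly for $\tau\in[1/2,1]$. As the sequences there are arbitrary,
$$H(x,\tau r)=(1+o(1))H(x,r)\qquad\text{as }r\to0$$
in the sense of quadratic forms, uniformly in $x$ and $\tau$. For $r$ bounded away from zero, $H$ is bounded, and $\det H\ge1$ by the concavity of $\det^{1/n}$. By iteration, for every $\sigma>0$,
$$C_\sigma^{-1}r^\sigma\,\Id\le H(x,r)\le C_\sigma r^{-\sigma}\,\Id\qquad\forall\,r\le1.$$
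Theorem \ref{t1} also shows that $H(x,r)(x'-x)\cdot(x'-x)=(1+o(1))r^2$ when $r=\rho(x,x')\to0$. Hence \eqref{holder} holds on $P$ for $\rho$, and by Theorem \ref{t3} it holds on $P$ for $d$.

The upper bound extends to $B$ by joining $b$ to $b'$ with a bounded number of segments. For the lower bound we may assume $b,b'\notin\Sigma$. Join them by a curve in $B\setminus\Sigma$ of length at most $2d(b,b')$. Sorting the coordinates folds this curve onto a curve in $P$ of the same length, whose Euclidean diameter is therefore at most $\delta:=Cd(b,b')^\gamma$. So, along the original curve, each coordinate stays within $\delta$ of the finite set $\{b_0,\dots,b_{n+1}\}$. Being continuous, it varies by at most $2(n+2)\delta$. Thus $|b-b'|\le Cd(b,b')^\gamma$. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{c2}.}
By Theorem \ref{t1}, the left hand side of \eqref{expansion} equals $(1+o(1))\rho(b,x)^2/2$, and by Theorem \ref{t3} we can replace $\rho$ with $d$. For the last assertion, let $x\to b$ in $P$ along $V_I$ and along $V_J$. This is possible because the tangent cone of $P$ at $b$ is a product of cones in the three factors (see Section 5). \qed

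\section{Blow-ups at the boundary}

Let $S\subset\{0,\dots,n\}$ and $\e\ge0$. We say that a transport pair is of \emph{type} $(S,\e)$ if
$$\Omega=\{\lambda_m\ge0,\ m\in S\},\qquad\Omega'=\{\mu_m\ge0,\ m\in S\}$$
for some affine functions whose gradients satisfy \eqref{cartan}. We put $\e=0$ unless $S$ contains both $0$ and $n$. We write $A_S$ for the restriction of $A$ to $S$. If $I$ is a set of consecutive integers, then $A_I^{-1}$ has positive entries.

\medskip
\noindent\emph{Proof of Theorem \ref{t1}.} The proof has five steps.

\step{Step 1: Walls are sent to walls.}
Consider a transport pair whose sets are cut out by finitely many affine inequalities $\lambda_m\ge0$ and $\mu_l\ge0$, with $a_m\cdot e_l\le0$ for $m\ne l$. We claim that
\begin{equation}\label{walls}
x\in\Omega,\ \ \lambda_m(x)=0\quad\Longrightarrow\quad\mu_m(\nabla u(x))=0\ \text{ and }\ a_m\cdot e_m>0.
\end{equation}
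Indeed, let $y:=\nabla u(x)$ and $y_\tau:=y-\tau a_m$ for $\tau>0$. The supremum defining $v(y_\tau)$ is attained at $x$, so $\nabla v(y_\tau)=x$. Since $\nabla v$ is injective on $\Omega'$, no $y_\tau$ belongs to $\Omega'$. Hence there is $l$ with $\mu_l(y)=0$ and $a_m\cdot e_l>0$, and this forces $l=m$. The same holds with the roles of $\Omega$ and $\Omega'$ exchanged.

\step{Step 2: Reflection.}

\begin{lemma}\label{reflect}
Consider a pair of type $(S_0,\e)$ with $0\in\Omega$, $u(0)=0$, and $\nabla u(0)=0$. Let $S$ be the set of walls through $0$, and assume that $a_m\cdot e_l=A_{ml}$ for $m,l\in S$. Then the reflections $R_m$, $m\in S$, generate a finite group $W_S$, and the function $\tilde u(Rx):=u(x)$ $(R\in W_S,\ x\in\Omega)$ is a smooth convex solution of $\det D^2\tilde u=1$ near $0$. If $S=S_0$, then $\tilde u$ is a quadratic form and $\Theta(0,\cdot)\equiv|B_1|/|W_S|$.
\end{lemma}

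\begin{proof}
By \eqref{walls}, the functions $\lambda_m$ and $\mu_m$ with $m\in S$ are linear. Since $A_S$ is positive definite, there is a scalar product $\langle\cdot,\cdot\rangle$ for which $\lambda_m=\langle e_m,\cdot\rangle$. The $R_m$ are then the simple reflections of a product of symmetric groups, which depends only on $S$. The cone $\{\lambda_m\ge0,\ m\in S\}$ meets each orbit exactly once, and the stabilizer of one of its points is generated by the reflections in the walls through that point \cite[Section 1.12]{H}. The same is true for the transposed action and the cone $\{\mu_m\ge0,\ m\in S\}$.

By \eqref{walls}, the points $x$ and $\nabla u(x)$ lie on the same walls. Hence $Rx\mapsto R^{-T}\nabla u(x)$ is well defined, continuous, injective, and volume-preserving. It is the gradient of $\tilde u$, so $\tilde u$ is $C^1$ and piecewise convex. Thus $\tilde u$ is a strictly convex Alexandrov solution of $\det D^2\tilde u=1$, and it is smooth by the interior regularity theory \cite{F}. If $S=S_0$ then $\tilde u$ is defined on all of $\R^n$, and it is quadratic by the theorem of J\"orgens, Calabi, and Pogorelov \cite{F}. The value of $\Theta$ follows.
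\end{proof}

\begin{remark}\label{rmk}
A point $b\in P\setminus\Sigma$ lies in $F_{n+1}$ or in $U_0$, and Lemma \ref{reflect} applies at $b$. In the corresponding chart the stabilizer of $b$ acts by $W_S$, and the potential differs from $\tilde u$ by an affine function. This recovers the smoothness of $g$ proved in \cite{AHJMM}.
\end{remark}

\step{Step 3: Limits of rescalings.}
Suppose that rescalings of a pair of type $(S,\e)$ converge as in Proposition \ref{known}(iii). We show that the limit is cut out by the limits of a subset $S'\subset S$ of the walls, and that it is of type $(S',\e')$ for some $\e'\ge0$, provided $S'\ne\{0,\dots,n\}$.

Multiply the rescaled functions $\lambda_m,\mu_m$ by positive constants so that their gradients have length one. They are nonnegative at the origin. So, along a subsequence, each of them converges to an affine function or to $+\infty$, and the finite limits cut out the limit sets. A limit which does not vanish anywhere on the corresponding set can be discarded. The inequalities $a_m\cdot e_l\le0$ for $m\neq l$ pass to the limit. By Step 1 the remaining indices are therefore the same for $\Omega$ and $\Omega'$. Call this set $S'$. Step 1 also gives $\lim a_m\cdot e_m>0$ for $m\in S'$.

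After multiplying $\mu_m$ by a bounded factor we can assume that $a_m\cdot e_m=2$ along the sequence, for $m\in S'$. In particular the reflections $R_m$ converge. The matrices $(a_m\cdot e_l)$ are now conjugate to \eqref{cartan} by positive diagonal matrices, and they have a finite limit. In the limit the zero entries remain zero, the entry $(0,n)$ is nonpositive, and $(a_m\cdot e_{m+1})(a_{m+1}\cdot e_m)=1$. One more diagonal conjugation makes all the entries next to the diagonal equal to $-1$, as desired.

\step{Step 4: A Liouville theorem.}

\begin{lemma}\label{liouville}
Consider a pair of type $(S,\e)$ with $S\ne\{0,\dots,n\}$ and $\inf_{x,r}\Theta(x,r)>0$. Then $\e=0$, and $u$ is a quadratic polynomial on $\Omega$.
\end{lemma}

\begin{proof}
Split $S$ into its maximal intervals. Since $S$ is proper, $0$ and $n$ do not lie in the same interval, so the matrix \eqref{cartan} restricted to $S$ is block triangular and invertible. Hence the walls of $\Omega$ have a common point. We translate so that this point is $0$, and normalize $u(0)=0$, $\nabla u(0)=0$. By \eqref{walls}, all the $\lambda_m$ and $\mu_m$ are linear. By Lemma \ref{reflect} it suffices to prove that $\e=0$, and we may assume $0,n\in S$.

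\emph{- Case 1: $u$ is $2$-homogeneous.} Let $I$ be the interval containing $0$, and define
\begin{equation}\label{Pi}
\Pi x:=\sum_{m,l\in I}(A_I^{-1})_{ml}\,\lambda_l(x)\,e_m,\qquad\varpi:=\sum_{m\in I}(A_I^{-1})_{m0}\,e_m.
\end{equation}
By \eqref{cartan}, $\lambda_m(\Pi x)$ equals $\lambda_m(x)$ for $m\in I$ and vanishes for $m\in S\setminus I$. So the field $\Pi x$ is tangent to all the walls of $\Omega$. Also
$$\Pi e_m=e_m\ \ (m\in I),\qquad\Pi e_n=-\e\varpi,\qquad\Pi e_m=0\ \ \text{for all other }m\in S.$$
Since $\mu_m(\Pi^Ty)=y\cdot\Pi e_m$, the field $\Pi^Ty$ is tangent to all the walls of $\Omega'$ except possibly the wall $n$. There we have $\mu_n(\Pi^Ty)=-\e\,\varpi\cdot y$. Note that $\varpi\cdot y$ is a positive combination of the $\mu_m(y)$, $m\in I$, so it is positive in the relative interior of that wall.

The functions $u$ and $v$ grow quadratically on the two cones. Hence the divergence theorem, applied to $e^{-u}\Pi x$ and to $e^{-v}\Pi^Ty$, gives
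\begin{align*}
\int_\Omega e^{-u}\,(\tr\Pi-\nabla u\cdot\Pi x)\,dx&=0,\\
\int_{\Omega'}e^{-v}\,(\tr\Pi-y\cdot\Pi\nabla v)\,dy&=\frac{\e}{|e_n|}\int_{\Omega'\cap\{\mu_n=0\}}e^{-v}\,\varpi\cdot y.
\end{align*}
By homogeneity $v(\nabla u(x))=x\cdot\nabla u(x)-u(x)=u(x)$. So the substitution $y=\nabla u(x)$ shows that the two left hand sides are equal, and therefore $\e=0$.

\emph{- Case 2: $u$ is arbitrary.} By Proposition \ref{known}(iii), the pair has a blow-up and a blow-down at the origin. In these limits $\Theta(0,\cdot)$ is constant, equal to $\Theta(0,0^+)$ and to $\Theta(0,\infty)$ respectively. So both limits are homogeneous. All walls pass through the origin, so by Step 3 both limits have the same set of walls $S$. By Case 1 and Lemma \ref{reflect},
$$\Theta(0,0^+)=|B_1|/|W_S|=\Theta(0,\infty).$$
By monotonicity $\Theta(0,\cdot)$ is constant. Hence $u$ is homogeneous, and Case 1 applies.
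\end{proof}

\step{Step 5: Conclusion.}
For the pair $(P,Q)$ we have $\Theta(x,r)\ge\Theta(x,1)\ge c>0$ for all $x\in P$ and $r\le1$. So a subsequence of the rescalings converges to a transport pair with $\Theta\ge c$ at all points and scales. The diameters of the sets $\{\rho(x_k,\cdot)\le r_k\}$ tend to zero, while their rescalings contain balls of a fixed radius. Hence $r_kL_k\to0$. Since $\sum_m(m+1)\lambda_m=1$, along a subsequence one of the numbers $\lambda_m(x_k)$ stays away from zero, and this wall disappears in the limit.

By Step 3 and Lemma \ref{liouville}, the limit is of type $(S,0)$ with $S$ proper, and its potential is quadratic. Composing $L_k$ with a fixed volume-preserving map, we make this potential equal to $|\xi|^2/2$. Then the two limit sets coincide, and by \eqref{walls} $e_m=c_ma_m$ with $c_m>0$. So the limit reflections are orthogonal. As $A$ is symmetric, $c_m$ is constant on each interval of $S$, and we can normalize it to be $1$. \qed

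\section{Logarithmic expansions}

\noindent\emph{Proof of Theorem \ref{t2}.}
We assume that $b=0$, $u(0)=0$, and $\nabla u(0)=0$. Let $S$ be the set of walls through $0$. Its first and last intervals are $I=\{0,\dots,p-1\}$ and $J=\{n+1-q,\dots,n\}$. With $\Pi$ and $\varpi$ as in \eqref{Pi}, we correct the reflection in the wall $n$ by setting
$$\hat e_n:=e_n-\Pi e_n=e_n+(n+2)\varpi,\qquad\hat e_m:=e_m\quad(m\in S,\ m\ne n).$$
Then $a_m\cdot\hat e_l=A_{ml}$ for $m,l\in S$, so the reflections $\hat R_mx:=x-\lambda_m(x)\hat e_m$ generate a finite group $W$. After a volume-preserving linear change of variables, $W$ consists of orthogonal maps. Near $0$ the simplex $P$ coincides with the cone
$$\Gamma:=\{x:\hat e_m\cdot x\ge0\ \ \forall\,m\in S\}.$$
Let $V_I$ and $V_J$ be spanned by the $\hat e_m$ with $m\in I$ and $m\in J$ respectively. These spaces are orthogonal. Let $V_K$ be the orthogonal complement of their sum.

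Let $\mathcal T$ be the group of linear maps with determinant $1$ that commute with $W$ and preserve $\Gamma$. The intervals of $S$ give pairwise distinct, absolutely irreducible representations of $W$. So any $T\in\mathcal T$ preserves $V_K$, and acts on $V_I$ and $V_J$ as multiplication by positive numbers $t_I$ and $t_J$.

We say that $(r,T)\in(0,1)\times\mathcal T$ is \emph{$E$-good} if $rT(\Gamma\cap B_1)$ is contained in $P$ and meets no wall outside $S$, and if there is a $W$-invariant affine function $\ell$ such that
$$U(\xi):=r^{-2}u(rT\xi)-\ell(\xi)=\tfrac12|\xi|^2+w(\xi),\qquad|w|\le E\quad\text{in }\Gamma\cap B_1.$$
By \eqref{walls}, $U$ satisfies
\begin{equation}\label{neumann}
\hat e_m\cdot\nabla U=0\ \text{ on the wall }m\ne n,\qquad\hat e_n\cdot\nabla U=\e\,\varpi\cdot\nabla U\ge0\ \text{ on the wall }n,
\end{equation}
where from now on $\e:=(n+2)\,t_J/t_I$.

\step{Step 1: Good normalizations.}
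Let $(r,T)$ be $E$-good with $E\le\delta$, where $\delta$ is a small constant. Extend $U$ and $w$ to $B_1$ as $W$-invariant functions. By the sign in \eqref{neumann}, the extension of $U$ is convex. Its Monge--Amp\`ere measure is at least Lebesgue measure, and so $\Delta w\ge0$ in the sense of distributions. Convexity and the Caccioppoli inequality for bounded subharmonic functions give
\begin{equation}\label{grad}
\sup_{B_{9/10}}|\nabla w|\le C\sqrt E,\qquad\int_{B_{9/10}}|\nabla w|^2\le CE^2.
\end{equation}
Evaluating \eqref{neumann} at a fixed point in the relative interior of the wall $n$, we get $\e\le C\sqrt E$. Also $|\ell|\le C\sqrt E$ in $B_1$, because $u\ge0=u(0)$ and $\Gamma$ contains the fixed space of $W$.

We claim that for small $r$ there are $E(r)$-good pairs $(r,T)$ with $E(r)\to0$. Apply Theorem \ref{t1} with $x_k=0$. In the variable $\xi$, the reflections $R_m$ converge to orthogonal reflections, and $\Pi$ converges to the orthogonal projection onto the span of the $\nabla\lambda^\infty_m$, $m\in I$. This span is orthogonal to $\nabla\lambda_n^\infty$. Hence $\hat R_n=\Id-(\Id-\Pi)(\Id-R_n)$ has the same limit as $R_n$. So the quadratic form $|L_k^{-1}x|^2$ is $W$-invariant up to a factor $1+o(1)$. We average it over $W$ and normalize its determinant. The resulting form is $|T^{-1}x|^2$ for some $T\in\mathcal T$, and this proves the claim.

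If $(r,T)$ and $(r,T')$ are both $\delta$-good, then $rT(\Gamma\cap B_{1/2})$ and $rT'(\Gamma\cap B_{1/2})$ are both comparable to $\{u\le r^2/8\}\cap P$. By $W$-invariance, $T^{-1}T'$ and its inverse are bounded, so the two values of $\e$ are comparable. Together with the claim and the bound $\e\le C\sqrt E$, this gives
\begin{equation}\label{small}
\e\to0\quad\text{as }r\to0,\text{ uniformly among $\delta$-good pairs}.
\end{equation}

\step{Step 2: Comparison with a reflected solution.}
The next lemma adapts the comparison principle of \cite[Lemma 5.1]{CF}.

\begin{lemma}\label{decay}
There are $\theta,\delta\in(0,1/4)$ and $C>0$ with the following property. If $(r,T)$ is $E$-good with $E\le\delta$, then there is a symmetric $M\in\mathcal T$ such that $|M-\Id|\le CE$ and $(\theta r,TM^{-1/2})$ is $(E/4+C\e)$-good.
\end{lemma}

\begin{proof}
Let $\bar U$ be the convex solution of $\det D^2\bar U=1$ in $B_{9/10}$ with $\bar U=U$ on the boundary. It is $W$-invariant. By comparison, $\bar U\ge U$ and $\bigl|\bar U-|\xi|^2/2\bigr|\le E$. We show that
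\begin{equation}\label{compare}
\bar U\le U+C\e.
\end{equation}
Choose $\nu\in\R^n$ with $\hat e_m\cdot\nu=1$ for all $m\in S$, and consider $\phi:=\bar U-U+C_0\e\,\nu\cdot\xi$ on $\Gamma\cap\overline B_{9/10}$.

Let $\xi\in B_{9/10}$ lie exactly on the walls of a nonempty set $S'\subset S$. There is a vector $e=\sum_{m\in S'}c_m\hat e_m$, with $c_m>0$ and $\sum c_m=1$, which points into $\Gamma$ at $\xi$. The point $\xi$ is the barycenter of the orbit of $\xi+\tau e$ under the stabilizer of $\xi$. So $\bar U(\xi+\tau e)\ge\bar U(\xi)$ by convexity. By \eqref{neumann} and \eqref{grad}, $e\cdot\nabla U(\xi)\le C\e$. Since $\nu\cdot e=1$, for $C_0$ large $\phi$ increases in the direction $e$, and $\xi$ is not a maximum point.

In the interior of $\Gamma$, the functions $U$ and $\bar U+C_0\e\,\nu\cdot\xi$ have the same Monge--Amp\`ere measure. By the comparison principle, the set of maximum points of $\phi$ cannot be a compact subset of the interior of $\Gamma\cap B_{9/10}$. So the maximum is attained on $\partial B_{9/10}$, and \eqref{compare} follows.

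For $\delta$ small, the interior estimates \cite{F} bound all derivatives of $\bar U$ in $B_{0.6}$. The difference $\bar U-|\xi|^2/2$ thus solves a linear elliptic equation with smooth coefficients, and its $C^3$ norm in $B_{1/2}$ is at most $CE$. The second order Taylor polynomial of $\bar U$ at $0$ is $W$-invariant. Its Hessian $M$ belongs to $\mathcal T$ and satisfies $|M-\Id|\le CE$. In $B_{2\theta}$ this polynomial differs from $U$ by at most $CE\theta^3+C\e$. We conclude by choosing $\theta$ small and then $\delta$ small.
\end{proof}

By Step 1 and \eqref{small}, we can iterate Lemma \ref{decay} starting from a small radius $r_0$. We obtain $E_k$-good pairs $(r_k,T_k)$ with
$$r_k=\theta^kr_0,\qquad T_{k+1}=T_kM_k^{-1/2},\qquad E_{k+1}=E_k/4+C\e_k\le\delta,\qquad\e_k\to0.$$
For $\delta$ small we have $\e_k/2\le\e_{k+1}\le2\e_k$, so $E_{k+1}/\e_{k+1}\le E_k/(2\e_k)+C$. Therefore
\begin{equation}\label{Ee}
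E_k+|M_k-\Id|\le C\e_k,
\end{equation}
where from here on the constants may depend on $r_0$.

\step{Step 3: The flux through the wall $n$.}
Fix a smooth convex function $\eta$ on $\R$ which is positive on $(-\infty,1/8)$ and vanishes on $[1/8,\infty)$. Let $\Lambda$ be a traceless symmetric matrix commuting with $W$, with $|\Lambda|\le1$, and let $\Lambda_I,\Lambda_J$ be its eigenvalues on $V_I,V_J$. Set $G_\Lambda(\xi):=\eta''(|\xi|^2/2)\,\Lambda\xi\cdot\xi$. We claim that, for a $C\e$-good pair with $\e$ small,
\begin{equation}\label{flux}
\int_\Gamma(\xi\cdot\nabla w-2w)\,G_\Lambda=\kappa_0\,\e\,(\Lambda_I-\Lambda_J)+O(\e^2),
\end{equation}
where $\kappa_0>0$ is a constant.

Let $V$ be the dual potential of $U$. The rescaled target is contained in the cone
$$\Gamma_\e:=\{y:\ \hat e_m\cdot y\ge0\ \ (m\in S,\ m\ne n),\ \ (\hat e_n-\e\varpi)\cdot y\ge0\}\subset\Gamma.$$
Hence, at its points in $B_{4/5}$, we have $V=|y|^2/2+O(\e)$ and $\nabla V=y+O(\sqrt\e)$. By \eqref{walls} the target coincides with $\Gamma_\e$ in $B_{4/5}$. In particular, the integrands below vanish outside $B_{4/5}$ in both variables.

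The field $\Lambda\xi$ is tangent to all walls of $\Gamma$, so
$$\int_\Gamma\eta'(U)\,\nabla U\cdot\Lambda\xi\,d\xi=0.$$
The field $\Lambda y$ is tangent to all walls of $\Gamma_\e$ except the wall $n$, where
$$(\hat e_n-\e\varpi)\cdot\Lambda y=-\e(\Lambda_I-\Lambda_J)\,\varpi\cdot y.$$
So the divergence theorem gives
\begin{gather*}
\int_{\Gamma_\e}\eta'(V)\,\nabla V\cdot\Lambda y\,dy=\kappa_0\,\e\,(\Lambda_I-\Lambda_J)+O(\e^2),\\
\kappa_0:=\frac1{|\hat e_n|}\int_{\Gamma\cap\{\hat e_n\cdot y=0\}}\eta(|y|^2/2)\,\varpi\cdot y>0.
\end{gather*}
We substitute $y=\nabla U(\xi)$ and subtract the first identity from the second. Since $V(\nabla U)-U=\xi\cdot\nabla w-2w$, a Taylor expansion of $\eta'$ yields \eqref{flux} with an additional error $O\bigl(\int_{B_{9/10}}(w^2+|\nabla w|^2)\bigr)$. By \eqref{grad} this error is $O(\e^2)$, and the claim is proved.

\step{Step 4: Evolution of the normalization.}
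There is $c>0$ such that $\frac12\int_\Gamma(N\xi\cdot\xi)G_\Lambda=c\tr(N\Lambda)$ for every symmetric $N$ commuting with $W$. Moreover $\int_\Gamma\ell\,G_\Lambda=0$ for every $W$-invariant affine $\ell$. Both facts follow by extending the integrals to $\R^n$. Let $w_k$ be the function $w$ associated to $(r_k,T_k)$. Define a traceless symmetric matrix $N_k=O(\e_k)$, commuting with $W$, by
$$c\tr(N_k\Lambda)=\int_\Gamma w_k\,G_\Lambda\qquad\text{for all }\Lambda.$$

For $\tau\in[\theta,1]$ the pair $(\tau r_k,T_k)$ is $C\e_k$-good, with $w=w_{k,\tau}:=\tau^{-2}w_k(\tau\,\cdot)$ and the same value of $\e$. The left hand side of \eqref{flux} is $\tau\frac d{d\tau}\int_\Gamma w_{k,\tau}G_\Lambda$. Integrating in $\tau$, we find
$$\int_\Gamma w_{k,\theta}\,G_\Lambda=c\tr(N_k\Lambda)-\kappa_0|\log\theta|\,\e_k(\Lambda_I-\Lambda_J)+O(\e_k^2).$$
On the other hand, up to an invariant affine function,
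$$w_{k,\theta}(\xi)=\tfrac12(M_k-\Id)\xi\cdot\xi+w_{k+1}(M_k^{1/2}\xi).$$
So by \eqref{Ee} the same integral equals $c\tr\bigl((M_k-\Id+N_{k+1})\Lambda\bigr)+O(\e_k^2)$.

Let $\Lambda_0$ be equal to $\Id/p$ on $V_I$, to $-\Id/q$ on $V_J$, and to $0$ on $V_K$. Then $\Lambda_I-\Lambda_J=\tr(\Lambda_0\Lambda)$. Also $\tr(M_k-\Id)=O(\e_k^2)$, since $\det M_k=1$. We conclude that, with $\kappa:=\kappa_0|\log\theta|/c$,
$$M_k-\Id=N_k-N_{k+1}-\kappa\,\e_k\Lambda_0+O(\e_k^2).$$
In terms of $\tilde T_k:=T_k(\Id-N_k/2)$, this reads
\begin{equation}\label{flow}
\tilde T_{k+1}=\tilde T_k\Bigl(\Id+\frac\kappa2\,\e_k\Lambda_0+O(\e_k^2)\Bigr),
\end{equation}
where all matrices preserve $V_I$, $V_J$, and $V_K$.

Let $\tilde\e_k=\e_k+O(\e_k^2)$ be $n+2$ times the ratio of the eigenvalues of $\tilde T_k$ on $V_J$ and $V_I$. By \eqref{flow},
$$\frac1{\tilde\e_{k+1}}=\frac1{\tilde\e_k}+\kappa'+O(\e_k),\qquad\kappa':=\frac\kappa2\Bigl(\frac1p+\frac1q\Bigr).$$
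Since $\e_k\to0$, this gives first $\e_k=O(1/k)$, and then $\e_k=1/(\kappa'k)+O(k^{-2}\log k)$. Inserting this into \eqref{flow}, we see that
$$k^{-\frac q{p+q}}\,T_k|_{V_I},\qquad k^{\frac p{p+q}}\,T_k|_{V_J},\qquad T_k|_{V_K}$$
converge to invertible limits.

Finally, any $x\in P\setminus\{0\}$ close to $0$ can be written as $x=r_kT_k\xi$ with $\theta/2\le|\xi|<1$ and $k$ large. Since $|\ell|+|w_k|\le C\sqrt{\e_k}$, we have $u(x)=(1+o(1))|T_k^{-1}x|^2/2$. As $L=(1+o(1))k|\log\theta|$, this proves \eqref{expansion}. \qed

\section{Gromov--Hausdorff convergence}

The idea of combining convergence on the generic region with comparison geometry goes back to \cite{GTZ,Li1}. Here Theorem \ref{t0} gives no information over the boundaries of the faces, and Steps 1 and 2 below take care of this. Integrals and volumes on $B$ refer to the uniform probability measure.

\medskip
\noindent\emph{Proof of Theorem \ref{t3}.}
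For $z\in X_t$ set
$$\hat\beta_l(z):=\min\Bigl\{1,\ s^{-1}\log\bigl(\max_i|z_i|/|z_l|\bigr)\Bigr\},\qquad\pi_t(z):=\frac{\hat\beta(z)}{\sum_l\hat\beta_l(z)}\in B.$$
The equation of $X_t$ gives $\sum_l\hat\beta_l\ge1/2$ for small $t$. Over a compact subset of $F_j$, the polynomial $f$ is exponentially close to a nonzero multiple of $z_j^{n+2}$. So $\pi_t-x\to0$ there, in $C^1$ with respect to $(x,\vartheta/s)$. By Theorem \ref{t0}, over compact subsets of the open faces,
\begin{equation}\label{semiflat}
g_t=(1+o(1))\sum_{l,l'}\psi_{ll'}\,(dx_l\,dx_{l'}+s^{-2}d\vartheta_l\,d\vartheta_{l'}),
\end{equation}
and the density of $(\pi_t)_\sharp\vol_t$ tends uniformly to $1$.

\step{Step 1: The upper bound.}
We claim that, if $\pi_t(z_t)\to b$ and $\pi_t(z_t')\to b'$ with $b,b'$ in the open faces, then
\begin{equation}\label{upper}
\limsup_{t\to0}d_t(z_t,z_t')\le d(b,b').
\end{equation}
By \eqref{semiflat}, over the open faces the torus fibres shrink to points, and curves can be lifted with converging lengths. A curve in $B\setminus\Sigma$ can be perturbed so that it leaves the open faces only at finitely many points. We can also arrange that each of these points has exactly two vanishing coordinates $\beta_j=\beta_{j'}=0$. It then lies in some star $U_i$. So it suffices to cross from $F_j$ to $F_{j'}$ near such a point with arbitrarily small length.

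Use the coordinates $x_l=\beta_l-\beta_j$ of $U_i$, and define $z_l$ for $l\ne i$ by \eqref{param}. In a $\delta$-neighbourhood of the point we have
$$|z_l|\le e^{\delta s}\quad(l\ne i),\qquad|t|\Big/\prod_{l\ne i}|z_l|\le\exp\Bigl(-s\Bigl(\frac1{n+2}-C\delta\Bigr)\Bigr).$$
For small $\delta$, the contraction principle shows that $z_i=-tf(z)/\prod_{l\ne i}z_l$ has a unique solution in the unit disc. This solution is holomorphic in the other variables. Thus \eqref{param} is a parametrization on both sides of $\{x_{j'}=0\}$.

Let $\phi_t(x,\vartheta):=s^{-1}\Phi_t(z)$, and let $\bar\phi_t(x)$ be its mean in $\vartheta$. By Theorem \ref{t0}, $\nabla\bar\phi_t\to\nabla(\psi+\beta_j)$ off $\{x_{j'}=0\}$. Take $x\in F_j$ and $x'\in F_{j'}$ in this neighbourhood, and put $h:=x'-x$. For fixed $\vartheta$, the curve $\tau\mapsto(x+\tau h,\vartheta)$ has squared speed
$$D^2_{xx}\phi_t(h,h)+s^2D^2_{\vartheta\vartheta}\phi_t(h,h).$$
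The second term has mean zero in $\vartheta$. Hence, for some $\vartheta$ and for $t$ small, the squared length of this curve is at most
$$\bigl(\nabla\bar\phi_t(x')-\nabla\bar\phi_t(x)\bigr)\cdot h\le C|h|.$$
Since $|h|$ can be taken arbitrarily small, \eqref{upper} follows.

\step{Step 2: An energy bound.}
We claim that
\begin{equation}\label{energy}
\int_{X_t}|\nabla\pi_t|^2\,d\vol_t\le C.
\end{equation}
Let $\phi_l:=s^{-1}\log(|z_l|/|z|)$ and $\omega_{FS}:=\ii\,\partial\bar\partial\log|z|$. Choose a smooth convex function $\chi$ which is constant on $(-\infty,-3]$, with $0\le\chi'\le1$ and with $\chi''\ge c>0$ on $[-2,0]$. Then
$$\ii\,\partial\bar\partial\chi(\phi_l)\ge\chi''(\phi_l)\,\ii\,\partial\phi_l\wedge\bar\partial\phi_l-s^{-1}\omega_{FS}.$$
We integrate against $\omega_t^{n-1}$ and use that $\omega_t$ is cohomologous to $\frac2s\omega_{FS}$. This gives $\int_{\{\phi_l\ge-2\}}|\nabla\phi_l|^2\,d\vol_t\le C$. Since $\pi_t$ is a uniformly Lipschitz function of the functions $\max\{\phi_l,-2\}$, we obtain \eqref{energy}.

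\step{Step 3: A lower bound by test functions.}

\begin{lemma}\label{segment}
Let $Z_1,Z_2$ be compact sets with nonempty interior contained in the open faces, and let $D_t$ be the supremum of $d_t$ on $\pi_t^{-1}(Z_1)\times\pi_t^{-1}(Z_2)$. If $F$ is bounded and locally Lipschitz on $B\setminus\Sigma$, then
$$\inf_{Z_1}F-\sup_{Z_2}F\le\Bigl(1+\frac{C_n}{\min\{|Z_1|,|Z_2|\}}\int_B(|\nabla F|_g-1)_+\Bigr)\liminf_{t\to0}D_t.$$
\end{lemma}

\begin{proof}
Assume first that $F$ is Lipschitz on $B$. Let $F_t:=F\circ\pi_t$ and $h_t:=(|\nabla F_t|-1)_+$, where $|\nabla F_t|$ denotes the pointwise Lipschitz constant. Then
\begin{equation}\label{ht}
\limsup_{t\to0}\int_{X_t}h_t\,d\vol_t\le\int_B(|\nabla F|_g-1)_+.
\end{equation}
Indeed, over a compact subset $Z$ of the open faces this follows from \eqref{semiflat}. By \eqref{energy} and the Cauchy--Schwarz inequality, the rest of $X_t$ contributes at most $C|B\setminus Z|^{1/2}+o(1)$.

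If $\gamma_{zz'}$ is a minimizing geodesic, then $F_t(z)-F_t(z')\le d_t(z,z')+\int_{\gamma_{zz'}}h_t$. Let $Y_i:=\pi_t^{-1}(Z_i)$. Since $g_t$ is Ricci-flat, the segment inequality of Cheeger and Colding \cite[Theorem 2.11]{CC} states that
$$\int_{Y_1\times Y_2}\int_{\gamma_{zz'}}h_t\le C_nD_t\bigl(\vol_t(Y_1)+\vol_t(Y_2)\bigr)\int_{X_t}h_t\,d\vol_t.$$
Averaging over $Y_1\times Y_2$ and using \eqref{ht}, we get the result for Lipschitz $F$.

In general, let $\zeta_\delta$ be a cutoff which vanishes in the Euclidean $\delta$-neighbourhood of $\Sigma$, equals $1$ outside its $2\delta$-neighbourhood $\mathcal N$, and has Lipschitz constant $C/\delta$. We have $|\mathcal N|\le C\delta^2$ and $\int_P\tr(D^2u)^{-1}=\int_Q\Delta v<\infty$. Therefore
$$\int_B|\nabla\zeta_\delta|_g\le\frac C\delta\,|\mathcal N|^{1/2}\Bigl(\int_{\mathcal N\cap P}\tr(D^2u)^{-1}\Bigr)^{1/2}\to0.$$
We apply the first case to $\zeta_\delta F$ and let $\delta\to0$.
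\end{proof}

\step{Step 4: Convergence.}
Apply Lemma \ref{segment} with $F=d(b,\cdot)$ and with small balls $Z_1,Z_2$ around $b'$ and $b$. Since $|\nabla F|_g\le1$, together with \eqref{upper} this shows that
$$d_t(z,z')-d(\pi_t(z),\pi_t(z'))\to0$$
uniformly for $z,z'\in\pi_t^{-1}(Z)$, for every compact subset $Z$ of the open faces.

Choose $Z$ with $|B\setminus Z|<\delta$, and put $D:=1+\sup d$. For small $t$ the set $\pi_t^{-1}(Z)$ has diameter at most $D$ and volume at least $1-2\delta$. If a point of $X_t$ lies at distance $r$ from this set, the Bishop--Gromov inequality gives
$$\Bigl(\frac r{r+D}\Bigr)^{2n}\le\frac{2\delta}{1-2\delta}.$$
So, as $\delta\to0$, the sets $\pi_t^{-1}(Z)$ and $Z$ become dense in $X_t$ and in $B$ respectively. Hence $(X_t,d_t)$ converges to the metric space associated to the pseudo-distance $d$. It remains to study $d$ at small scales.

\step{Step 5: Tangent cones.}
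Let $b_k\in B$ and $r_k\to0$. Up to permutations we can assume that $b_k=x_k\in P$, and we apply Theorem \ref{t1}. The gradients of the $\lambda^\infty_m$ are linearly independent. So, after composing the rescalings with affine maps that converge to the identity, the walls $m\in S$ are exactly those of $P_\infty$.

The orthogonal reflections in these walls generate a finite group. We identify it with the group of permutations generated by the transpositions $(m\ \,m+1)$, $m\in S$, and we extend the map $x\mapsto\xi$ equivariantly. This gives a piecewise affine chart from a neighbourhood of $x_k$ in $B$ onto an open subset of $\R^n$, which contains any given ball for $k$ large. In this chart $r_k^{-2}g$ becomes an invariant metric $g_k$, equal to $D^2u_k$ in $P_\infty$. Write $\hat d_k:=d/r_k$.

The reflecting hyperplanes cut any segment of $\R^n$ into a bounded number of pieces. On each piece we use $d\le\rho$ and the $C^1$ convergence of $u_k$. This gives, locally uniformly,
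\begin{equation}\label{up2}
\hat d_k(\xi,\xi')\le|\xi-\xi'|+o(1).
\end{equation}

For the opposite inequality, note that $g_k$ converges to the Euclidean metric off the reflecting hyperplanes, by the interior estimates for the Monge--Amp\`ere equation. Moreover $\tr g_k^{-1}$ is bounded in $L^1_{\rm loc}$. Indeed, its integral over a bounded part of $P_\infty$ is controlled by the integral of $\Delta v_k$ over a bounded set, and the dual potentials $v_k$ are convex and locally uniformly Lipschitz.

Fix $\xi\neq\xi'$ off the reflecting hyperplanes, and let $F_0:=(|\xi-\xi'|-|\cdot-\xi|)_+$. The functions $(|\nabla F_0|_{g_k}-1)_+$ are supported in a fixed ball, are bounded in $L^2$, and tend to zero almost everywhere. So they tend to zero in $L^1$. For each fixed $k$ we apply Lemma \ref{segment} to $F=r_kF_0$, extended by zero to $B$. As $Z_1,Z_2$ we take the balls of small radius $\delta$ around $\xi,\xi'$ in the chart. Both their volumes and the integral in the lemma carry the same factor $r_k^n$. Using \eqref{upper} and \eqref{up2} to bound $D_t$, we obtain
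$$|\xi-\xi'|-2\delta\le(1+o(1))\bigl(\hat d_k(\xi,\xi')+2\delta+o(1)\bigr)\qquad\text{as }k\to\infty.$$
Hence $\hat d_k(\xi,\xi')\to|\xi-\xi'|$, and by \eqref{up2} the convergence is locally uniform on $\R^n\times\R^n$.

A curve which starts near $x_k$ and leaves the ball $B_R$ of the chart must cross $\partial B_R$. So all points of $B$ outside this ball are at $\hat d_k$-distance at least $R-o(1)$ from $x_k$. This proves that $(B,d/r_k,b_k)\to\R^n$.

Now take $x_k=b$ fixed. Since $r_kL_k\to0$, the unit balls of the charts shrink to $b$, while their complements are at distance at least $r_k/2$ from $b$. Hence $d(b,b')>0$ for all $b'\ne b$. Thus $d$ is a continuous distance on the compact space $B$, and it induces the usual topology.

Finally, given $x_k\ne x_k'$ in $P$ with $|x_k-x'_k|\to0$, take $r_k:=\rho(x_k,x_k')$. By Theorem \ref{t1} the points $x_k'$ have coordinates $\xi_k$ with $|\xi_k|\to1$. Therefore $d(x_k,x_k')/\rho(x_k,x_k')\to1$, and the proof is complete. \qed

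\end{document}
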